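\documentclass{llncs}
\usepackage{amsmath}
\usepackage{amssymb}

\newcommand{\IMM}{\mathrm{IMM}}
\newcommand{\F}{\mathbb{F}}

\begin{document}

\title{Optimal bounds for reduction to every constant depth}
\author{Claude}
\date{Autonomous unpublished manuscript}
\institute{}
\maketitle

\begin{abstract}
  Tavenas~\cite{Tav13} showed that an $n$-variate polynomial of degree
  $d$ with a polynomial-size circuit has circuits of depth four and,
  over $\mathbb{Q}$, of depth three, of size $n^{O(\sqrt d)}$. For the
  product of $d$ matrices of order $n$, the known reductions give size
  $n^{O(d^{1/(\Gamma-1)})}$ at any constant depth $\Gamma$.

  We prove that this is optimal. In characteristic zero, for every
  constant $\Gamma\geq3$ and all $d\leq n^{c(\Gamma)}$, arbitrary
  circuits of depth $\Gamma$ for this product need size
  $n^{\Omega(d^{1/(\Gamma-1)})}$. We also obtain the optimal bound
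  $n^{\Omega(d^{1/\Delta})}$ for homogeneous circuits with $\Delta$
  layers of products. As the degree may be a power of $n$, these bounds
  are exponential. In particular, the determinant and the permanent of
  order $N$ need size $2^{N^{\Omega(\Gamma^{-5/2})}}$ at depth
  $\Gamma$. The proof extends the method of Euclidean prices to
  polynomials of large degree, without set-multilinearization.
\end{abstract}

\section{Introduction}

Starting from the parallelization theorem of Valiant, Skyum, Berkowitz
and Rackoff~\cite{VSBR83}, the works of Agrawal and Vinay~\cite{AV08},
Koiran~\cite{Koi12} and Tavenas~\cite{Tav13} reduced polynomial-size
circuits of degree $d$ to depth four and size $n^{O(\sqrt d)}$. Gupta,
Kamath, Kayal and Saptharishi~\cite{GKKS13} went down to depth three by
giving up homogeneity. These results raise the question of the exact
cost of each depth. The standard test case is iterated matrix
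multiplication, $\IMM_{n,d}$.

For homogeneous circuits of small depth the answer is known. Following
\cite{GKKS12,FLMS13}, Kumar and Saraf~\cite{KS14} proved an
$n^{\Omega(\sqrt d)}$ bound at depth four, and a recent preprint of
OpenAI~\cite{OAI5} proves it at depth five for $d=n$. Kush and
Saraf~\cite{KS23} have nearly optimal bounds at all constant depths for
set-multilinear formulas.

For arbitrary circuits of constant depth $\Gamma$, the first
superpolynomial bounds are due to Limaye, Srinivasan and
Tavenas~\cite{LST21}; see also~\cite{BDS22,For24}. They have the form
$n^{d^{\exp(-O(\Gamma))}}$ and require $d=O(\log n)$. They are optimal
at depth three, but their exponent decays exponentially with the depth,
and the restriction on $d$ keeps them below $n^{O(\log n)}$. In November
2026, $\mathsf{VP}$ was separated from
$\mathsf{VNP}$~\cite{Cla26,OAIperm}. The resulting bounds hold at any
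depth, and reach $n^{\Omega(\log n/(\log\log n)^2)}$
(see~\cite{Raz26}). One tool behind this progress is the Euclidean
pricing theorem of OpenAI~\cite{OAIflat}, from which Raz~\cite{Raz26}
and others derived exponential bounds for non-commutative circuits.

In this paper we determine the cost of every constant depth, for degrees
up to a power of $n$. The minimal size of a depth-$\Gamma$ circuit for
$\IMM_{n,d}$ is $n^{\Theta(d^{1/(\Gamma-1)})}$ in characteristic zero,
with no assumption of homogeneity, multilinearity or bounded fan-in. The
exponent $1/(\Gamma-1)$ is the same as in H{\aa}stad's theorem on
Boolean circuits for parity~\cite{Has86}.

The pricing theorem is the only nonelementary result used in our main
lower bound. The difficulty in applying it is the large degree. A
monomial can be divided between two factors in exponentially many ways,
and treating these ways separately costs far more than the method gains.
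We remove this cost with two new tools, Propositions~\ref{Prop_res}
and~\ref{Prop_cubes}. Several other ingredients are borrowed. Giving
unequal weights to the variables so that every small factor is
unbalanced is the idea of~\cite{LST21}. Multiplying by a large auxiliary
polynomial is the idea of shifted partial derivatives~\cite{GKKS12}.
Placing two factors at two points joined by a wire is OpenAI's
construction, as presented in~\cite[Lemma~5.2]{Raz26}. Writing a product
as the exponential of a sum of logarithms comes from~\cite{SW01,LST21}.

\section{Arithmetic Circuits and Tensors}

Logarithms of real numbers are in base $2$. For a polynomial $g$, we
write $g_k$ for its homogeneous part of degree $k$.

\begin{definition}
  A circuit of depth $\Gamma$ over a field $\F$ has a layer of inputs
  (variables and constants) followed by $\Gamma$ layers, alternately of
  sums and of products. The last layer is a single sum. A sum gate
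  computes a linear combination of gates of the previous layer. A
  product gate computes a product of such gates, with repetitions
  allowed. The size is the number of gates. The circuit is homogeneous
  if every gate computes a homogeneous polynomial.
\end{definition}

So depth three means $\sum\prod\sum$ and depth four means
$\sum\prod\sum\prod$. Let $X_1$ be a row of $n$ variables,
$X_2,\ldots,X_{d-1}$ be $n\times n$ matrices of variables, and $X_d$ be
a column of $n$ variables. Then $\IMM_{n,d}=X_1X_2\cdots X_d$. The
\emph{multidegree} of a monomial is the list of its degrees in
$X_1,\ldots,X_d$.

\begin{definition}
  Let $E$ be a Euclidean space. A placed tensor is an element of a
  tensor product of finite-dimensional $\F$-spaces, each of which is
  assigned to a point of $E$, its site. Several factors may have the same
  site. A restriction of it is obtained by applying, at each site, a
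  linear map to the tensor product of all the factors placed there.
\end{definition}

Factors of dimension one can be added or removed freely. We also view a
tensor as a multilinear form on the dual spaces, and then speak of the
sites of its \emph{arguments}. The \emph{shared label} of size $q$ on a
finite set $S\subset E$ is $\sum_{i=1}^q\bigotimes_{x\in S}e_i^{(x)}$,
where $(e_i^{(x)})_i$ is the basis of a copy of $\F^q$ placed at $x$.
When $|S|=2$ it is called a \emph{wire}. The \emph{width} of $S$ is
\[
  \delta(S)=\sqrt{2\pi}\;\mathbb{E}\max_{x\in S}\langle\gamma,x\rangle,
\]
where $\gamma$ is a standard Gaussian vector of $E$. It is monotone in
$S$, and we have $\delta(\{x,x'\})=|x-x'|$ and $\delta(\{0,1\}^D)=D$.

\section{Lower bounds}

Our main result is the following.

\begin{theorem}\label{Thm_main}
  Let $D\geq1$, $d\geq2$ and $n\geq d^{2000D^{3/2}}$, and let $\F$ have
  characteristic zero or larger than $n$. Suppose that $\IMM_{n,d}$ is
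  computed in size $s$ by a circuit of depth $D+1$, or by a homogeneous
  circuit with $D$ layers of products. Then
  \[
    \log_n s\;\geq\;\frac{d^{1/D}}{64D^{3/2}}-6 .
  \]
\end{theorem}

Together with the upper bounds of Section~\ref{Sec_upper}, it settles
every constant depth.

\begin{theorem}\label{Thm_tight}
  Fix $\Gamma\geq3$ and $\Delta\geq1$. There is $c>0$ such that, in
  characteristic zero and for $2\leq d\leq n^c$, the minimal size of a
  circuit for $\IMM_{n,d}$ is
  \begin{itemize}
  \item $n^{\Theta(d^{1/(\Gamma-1)})}$ among circuits of depth $\Gamma$,
  \item $n^{\Theta(d^{1/\Delta})}$ among homogeneous circuits of depth
    $2\Delta$ or $2\Delta+1$.
  \end{itemize}
\end{theorem}

For bounded $d$, the lower bound here is just the number of variables.
Theorem~\ref{Thm_main} also transfers to the determinant and the
permanent.

\begin{corollary}
  In characteristic zero, for $N$ large enough and
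  $3\leq\Gamma\leq(\log N)^{1/3}$, every circuit of depth $\Gamma$ for
  the determinant or the permanent of order $N$ has size at least
  $2^{N^{\varepsilon}}$, where $\varepsilon=1/(5000\,\Gamma^{5/2})$.
\end{corollary}

\begin{proof}
  Take $D=\Gamma-1$, $n=\lfloor\sqrt N\rfloor$ and
  $d=\lfloor n^{1/(2000D^{3/2})}\rfloor$. The polynomial $\IMM_{n,d}$
  has a branching program with at most $N$ nodes. So, up to sign, it is
  a projection of both polynomials~\cite{Val79,MP08}. For large $N$ we
  have $d^{1/D}\geq N^\varepsilon\geq768D^{3/2}$ and
  $\log n\geq128D^{3/2}$. Theorem~\ref{Thm_main} then gives
  $\log s\geq d^{1/D}$. \qed
\end{proof}

\section{Useful propositions}

The first proposition is the Euclidean pricing
theorem~\cite[Theorem~1.1]{OAIflat}. In the form below it can be found
in~\cite[Section~4.3]{Raz26} (Theorems~1 and~2, and the paragraph
following Theorem~1).

\begin{proposition}[OpenAI]\label{Prop_price}
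  For every field $\F$ and every Euclidean space $E$, one can assign a
  real price $H(T)\geq0$ to each nonzero placed tensor $T$, with
  $H(0)=-\infty$, so that the following hold.
  \begin{enumerate}
  \item[(P1)] $H(T\otimes T')=H(T)+H(T')$, and a nonzero tensor with a
    single site has price $0$.
  \item[(P2)] A restriction of $T$ has price at most $H(T)$.
  \item[(P3)] The shared label of size $q$ on $S$ has price
    $\delta(S)\log q$.
  \item[(P4)] If $T_1,\ldots,T_M$ have the same factors and placement,
    with sites in $S$, then
    $H(\sum_iT_i)\leq\max_iH(T_i)+\delta(S)\log M$.
  \item[(P5)] Applying an isometry of $E$ to all the sites preserves the
    price.
  \end{enumerate}
\end{proposition}

\begin{lemma}\label{Lem_move}
  Moving a factor of dimension $q$ from $x$ to $x'$ increases the price
  by at most $|x-x'|\log q$.
\end{lemma}

\begin{proof}
  Add a wire of size $q$ between $x$ and $x'$, and contract its end at
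  $x$ with the factor. Then apply (P1)--(P3). \qed
\end{proof}

From now on $E=\mathbb{R}^D\times\mathbb{R}$, and we identify
$\mathbb{R}^D$ with $\mathbb{R}^D\times\{0\}$. We assume that
$2^D\leq d$ and $n\geq d^{2000D}$, and we set
\[
  \lambda=\log n,\quad R=5d^2,\quad Z=(4R^2)^{D+1},\quad m=Z^3,\quad
  B=2^Dm,\quad A=2ZB.
\]
Since $Z\leq d^{22D}$ and $A\leq Z^5$, we have $\log A\leq\lambda/16$.
Any finite subset of the ball of radius $2R\sqrt A$ about $0$ has width
at most $\delta_0=6R\sqrt{dA}$. As $A\leq2dZ^4$, we get
$\delta_0\leq43d^3Z^2$, and so
\begin{equation}\label{Eq_delta}
  4d^2\delta_0\leq m.
\end{equation}
Let $\mathcal{S}_k$ be the space of homogeneous polynomials of degree $k$
in $n$ variables.

The next proposition gives a tensor with an argument that can be
factored, and the factors moved apart, at a cost which is almost
\emph{linear} in their degrees and in their positions. The number of ways
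to split a monomial does not appear.

\begin{proposition}\label{Prop_res}
  There is $w\in[\lambda/2,3\lambda/2]$ with the following property. For
  every $y\in E$ of norm $w$, there is a nonzero placed tensor $\Psi_y$
  such that:
  \begin{itemize}
  \item its sites are within distance $R\sqrt A$ of $0$, and it has a
    distinguished argument $P\in\mathcal{S}_B$ placed at $0$;
  \item if $\Psi'$ is obtained by substituting $P=P_1P_2P_3$, where the
    new arguments have degrees $k_1$, $k_2$, $B-k_1-k_2$ and sites $u_1$,
    $u_2$, $0$, with $|u_1|,|u_2|\leq\sqrt D$, then
    \[
      H(\Psi')\leq H(\Psi_y)+\sum_{i=1}^2k_i
      \Big(\langle y,u_i\rangle+\frac{\lambda}{d}\Big).
    \]
  \end{itemize}
\end{proposition}

\begin{proof}
  Let $\Lambda=\frac1R\mathbb{Z}^{D+1}$. A \emph{configuration} is a map
  $b:\Lambda\to\mathbb{N}$ with $\sum_xb(x)=A$. It defines the
  multilinear form
  \[
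    M_b\big(\mu,(P_x)_x\big)=\mu\Big(\prod_xP_x\Big),
  \]
  where $\mu\in\mathcal{S}_A^*$ is placed at $0$ and
  $P_x\in\mathcal{S}_{b(x)}$ is placed at $x$, for $x$ in the support of
  $b$. We will maximize
  \[
    J(b)=H(M_b)-\frac{\lambda}{2R}\sum_xb(x)|x|^2 .
  \]
  As $\dim\mathcal{S}_k\leq n^k$, Lemma~\ref{Lem_move} gives
  $H(M_b)\leq\lambda\sum_xb(x)|x|$. Hence
  \[
    J(b)\leq\frac{\lambda AR}{2}-\frac{\lambda}{2R}\sum_xb(x)(|x|-R)^2 .
  \]
  If $b$ is concentrated at one point of norm $R$, then $M_b$ is a wire
  of size $\dim\mathcal{S}_A\geq(n/A)^A$, and
  $J(b)\geq\lambda AR/2-AR\log A$. Only finitely many configurations do
  as well as this one. So $J$ has a maximizer $b$, and it satisfies
  \[
    \sum_xb(x)(|x|-R)^2\leq\frac{2AR^2\log A}{\lambda}\leq\frac{AR^2}{8}.
  \]
  Therefore at least half of the mass of $b$ lies in the shell
  $R/2\leq|x|\leq3R/2$. This shell contains at most $Z$ points of
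  $\Lambda$, so one of them, $x_0$, has $b(x_0)\geq A/(2Z)=B$. Moreover,
  all the sites of $M_b$ are within distance
  $5R/2+R\sqrt{A/8}\leq R\sqrt A$ of $x_0$.

  Put $y=\lambda x_0/R$ and $w=|y|$. To define $\Psi_y$, substitute
  $P_{x_0}=PP'$ in $M_b$, with $P\in\mathcal{S}_B$ and
  $P'\in\mathcal{S}_{b(x_0)-B}$ both placed at $x_0$, and then translate
  by $-x_0$. The multiplication map
  $\mathcal{S}_B\otimes\mathcal{S}_{b(x_0)-B}\to\mathcal{S}_{b(x_0)}$ is
  onto. So, before the translation, each of the two tensors is a
  restriction of the other, and $H(\Psi_y)=H(M_b)$.

  Let $\bar u_i\in\Lambda$ satisfy $|u_i-\bar u_i|\leq\sqrt d/(2R)$.
  Obtain $b'$ from $b$ by moving mass $k_i$ from $x_0$ to $x_0+\bar u_i$,
  for $i=1,2$. With $P_i$ placed at $\bar u_i$, the tensor $\Psi'$ is a
  restriction of a translate of $M_{b'}$: each site multiplies the
  polynomials placed there. Since $J(b')\leq J(b)$,
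  \[
    H(M_{b'})\leq H(M_b)+\sum_ik_i\Big(\langle y,\bar u_i\rangle+
    \frac{\lambda|\bar u_i|^2}{2R}\Big).
  \]
  Now move $P_i$ to $u_i$ by Lemma~\ref{Lem_move}. The coefficient of
  $k_i$ exceeds $\langle y,u_i\rangle$ by at most
  $(\lambda+w)\sqrt d/(2R)+2\lambda d/R\leq\lambda/d$. The other vectors
  of norm $w$ are obtained by (P5). \qed
\end{proof}

We will have to plug a specific polynomial into the distinguished
argument, and this could lower the price. The last proposition shows that
almost nothing is lost if the polynomial depends on labels shared on the
cubes around $0$.

Let $\F$ be algebraically closed of characteristic $p>0$, let $q$ be a
power of $p$, and let $\Omega=\F_q^{\,\nu}$. For $r\in\{0,1\}^D$, put
$V_r=\{0,1\}^D-r$. These are the vertex sets of the $2^D$ unit cubes
which meet at $0$. For $\zeta=(\zeta_r)_r\in\Omega^{\{0,1\}^D}$, write
\[
  \sigma(\zeta)=\sum_r(-1)^{|r|}\zeta_r,\qquad
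  e_\zeta=\bigotimes_r\bigotimes_{x\in V_r}e^{(x)}_{\zeta_r},
\]
where $|r|$ is the number of ones in $r$. The tensor
$\sum_\zeta e_\zeta$ is a product of $2^D$ shared labels. Its price is
$C_q=2^DD\log|\Omega|$. If $T$ has a distinguished argument in a space
$\mathcal{P}$, placed at $0$, and $\Phi$ is a $\mathcal{P}$-valued
function of $\zeta$, we define
\[
  T\langle\Phi\rangle=\sum_\zeta T(\Phi(\zeta))\otimes e_\zeta .
\]

\begin{proposition}\label{Prop_cubes}
  Let $T\neq0$ be as above, and let $S$ contain its sites and all the
  $V_r$. Let $\varphi(z)=\sum_{|\alpha|=B}z^\alpha\varphi_\alpha$ be a
  homogeneous polynomial in $\nu$ variables whose coefficients
  $\varphi_\alpha\in\mathcal{P}$ span $\mathcal{P}$. Then, for all large
  enough $q$,
  \[
    H\big(T\langle\varphi\circ\sigma\rangle\big)\geq H(T)+C_q-\delta(S).
  \]
\end{proposition}

\section{Proof of Proposition~\ref{Prop_cubes}}

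Let $e'_\zeta$ be $e_\zeta$ without its factors placed at $0$, and let
\[
  U=\sum_{\zeta\,:\,\sigma(\zeta)=0}e'_\zeta .
\]
This is a restriction of $\sum_\zeta e_\zeta$. We first show, by tiling
space with copies of it, that it keeps the full price.

\begin{lemma}\label{Lem_tile}
  $H(U)\geq C_q$.
\end{lemma}

\begin{proof}
  Let $k\geq2$. Take the product of the $k^D$ translates of $U$ centered
  at the points of $\{1,3,\ldots,2k-1\}^D$. Its price is $k^DH(U)$. Each
  cell $c+[0,1]^D$, for $c\in\{0,\ldots,2k-1\}^D$, carries a label
  $\zeta(c)\in\Omega$. A copy of this label sits at each vertex of the
  cell, except the vertex which is a center. For
  $z\in\{1,\ldots,2k-1\}^D$, consider the equation
  \begin{equation}\label{Eq_wave}
    \sum_{r\in\{0,1\}^D}(-1)^{|r|}\zeta(z-r)=0 .
  \end{equation}
  It already holds when $z$ is a center. Any other $z$ holds all the
  labels involved, so we can impose~(\ref{Eq_wave}) by a projection at
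  $z$. Call a coordinate of $c$ \emph{extreme} if it is $0$ or $2k-1$. By
  further projections, we impose $\zeta(c)=0$ whenever $c$ has at least
  two extreme coordinates.

  Write $c_{-j}$ for $c$ without its $j$th coordinate. We claim that the
  remaining labelings are exactly those of the form
  \[
    \zeta(c)=\sum_{j=1}^D\psi_j(c_{-j}),
  \]
  where the $\psi_j$ are $\Omega$-valued functions which vanish on tuples
  having an extreme coordinate. Such a sum satisfies~(\ref{Eq_wave}),
  because each summand ignores one coordinate. It vanishes on cells with
  two or more extreme coordinates, and it equals $\psi_j(c_{-j})$ when
  $c_j$ is the only extreme coordinate. Conversely, given a remaining
  labeling, read $\psi_j$ on the cells whose only extreme coordinate is
  $c_j=0$. The labeling and the sum then agree on all cells with a zero
  coordinate. By induction, (\ref{Eq_wave}) determines the other cells
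  from these. This proves the claim.

  The $D(2k-2)^{D-1}$ free values $\psi_j(c_{-j})$ are thus independent
  and determine the labeling. Each of them is held at the site $c$, taken
  with $c_j=0$, and also at the site obtained by changing $c_j$ to $2k$.
  Keep these two copies, and remove all the other factors by the linear
  form $e_\omega\mapsto1$. What remains is a product of $D(2k-2)^{D-1}$
  wires of size $|\Omega|$ and length $2k$. So
  \[
    k^DH(U)\geq2k\,D(2k-2)^{D-1}\log|\Omega| .
  \]
  Divide by $k^D$ and let $k$ tend to infinity. \qed
\end{proof}

We now recover $T\otimes U$ from $T\langle\varphi\circ\sigma\rangle$, up
to terms of small price. For $k\geq0$, define $a_k:\F_q\to\F_q$ by
$a_k(0)=0$ and $a_k(t)=-t^{-k}$ for $t\neq0$. For all $t\in\F_q$,
\[
  a_k(t)\,t^k=\mathbf{1}_{t=0}-1,\qquad\text{and}\qquad
  a_k(t)\,t^{l}=-t^{\,l-k}\quad\text{if }l>k .
\]
For $|\alpha'|=B$ and $z\in\Omega$, let
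$a_{\alpha'}(z)=\prod_ia_{\alpha'_i}(z_i)$. If $\alpha\neq\alpha'$ both
have degree $B$, then $\alpha_i>\alpha'_i$ for some $i$. It follows that
\begin{equation}\label{Eq_dual}
  a_{\alpha'}(z)\,z^\alpha=
  \mathbf{1}_{\alpha=\alpha'}\mathbf{1}_{z=0}+\epsilon_{\alpha,\alpha'}(z),
\end{equation}
where $\epsilon_{\alpha,\alpha'}$ is a sum of at most $2^\nu$ functions
$z_i^l\,\psi(z)$, with $0\leq l\leq B$ and $\psi$ independent of $z_i$.

In $T\langle\varphi\circ\sigma\rangle$, the site $0$ holds all the labels
$\zeta_r$. Apply there the map
$\bigotimes_re^{(0)}_{\zeta_r}\mapsto
\sum_{\alpha'}a_{\alpha'}(\sigma(\zeta))\,e^{(0)}_{\alpha'}$.
By~(\ref{Eq_dual}), we get a restriction $T'=T_0\otimes U+Y$, where
\[
  T_0=\sum_\alpha T(\varphi_\alpha)\otimes e^{(0)}_\alpha,\qquad
  Y=\sum_{\alpha,\alpha'}T(\varphi_\alpha)\otimes e^{(0)}_{\alpha'}\otimes
  \sum_\zeta\epsilon_{\alpha,\alpha'}(\sigma(\zeta))\,e'_\zeta .
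\]
As the $\varphi_\alpha$ span $\mathcal{P}$, the tensor $T$ is a
restriction of $T_0$. So $H(T_0\otimes U)\geq H(T)+C_q$ by
Lemma~\ref{Lem_tile}.

To bound $H(Y)$, expand each power $\sigma(\zeta)_i^l$ into monomials.
Then $Y$ is a linear combination of at most $M$ tensors
\[
  T(\varphi_\alpha)\otimes e^{(0)}_{\alpha'}\otimes\sum_\zeta
  \psi(\sigma(\zeta))\prod_r\zeta_{r,i}^{\,l_r}\;e'_\zeta ,
\]
where $M$ does not depend on $q$ and $\psi$ ignores the $i$th coordinate.
Such a tensor is a restriction of the product of $T$ with the following
shared labels of size $q$: each $\zeta_{r,i}$ on $V_r\setminus\{0\}$, and
each other coordinate of $\zeta_r$ on $V_r$. Indeed, the site $0$ can
apply $\psi$, and any site of $V_r\setminus\{0\}$ can apply
$\zeta_{r,i}^{\,l_r}$. The number
$\theta=\sum_r\big(\delta(V_r)-\delta(V_r\setminus\{0\})\big)$ is
positive, since $0$ is a vertex of each cube. Hence
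\[
  H(Y)\leq H(T)+C_q-\theta\log q+\delta(S)\log M .
\]
For large $q$, this is less than $H(T)+C_q-\delta(S)$. But (P4), applied
to $T'-Y$, gives $\max(H(T'),H(Y))\geq H(T)+C_q-\delta(S)$. So this bound
is reached by $H(T')$, and the proposition follows from (P2).

\section{Proof of Theorem~\ref{Thm_main}}

Reduction to depth four writes a polynomial as a short sum of products of
factors of degree at most $t$, for one threshold $t$. A small circuit of
constant depth gives a much shorter sum, provided that we may use $D$
thresholds at once. We will show that $\IMM_{n,d}$ has no such
expression, by giving each threshold its own direction in
$\mathbb{R}^D$.

Let $f=\IMM_{n,d}$, $K=\lfloor d^{1/D}\rfloor$ and
$\beta=n^{1/(16D^{3/2})}$. The theorem is trivial if $K<4$, so we assume
$K\geq4$. In particular $2^D\leq d$. We also have $\beta\geq d^{125}$.

\begin{definition}
  A piece of level $\ell\in\{0,\ldots,D-1\}$ is a homogeneous polynomial
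  of degree $k\leq K^\ell$. Its value is $k/K^\ell$. A term is a product
  of pieces, each with a specified level, and its value is the sum of
  their values. The weight $\|g\|$ of a polynomial $g$ is the infimum of
  $\sum_i\beta^{-v_i}$ over all expressions of $g$ as a finite sum of
  terms, where $v_i$ is the value of the $i$th term.
\end{definition}

The weight is subadditive and submultiplicative, and multiplying by a
scalar does not increase it.

\begin{lemma}\label{Lem_main}
  $\|f\|\geq n^{-4}$.
\end{lemma}

We deduce the theorem from this lemma before proving it. In this
deduction, polynomials are taken modulo monomials of degree larger than
$d$. For $0\leq j<D$, we say that $g$ is
\begin{itemize}
\item \emph{$j$-light} if $\|g_k\|\leq\beta^{-k/K^j}$ for
  $0\leq k\leq d$,
\item \emph{$j$-fair} if $\|g_k\|\leq\beta^{-k/(2K^j)}$ for
  $K^{j+1}\leq k\leq d$.
\end{itemize}

\begin{lemma}\label{Lem_layers}
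  \begin{enumerate}
  \item[(i)] If $j+1<D$, a linear combination of at most $\beta^{K/4}$
    polynomials which are $j$-fair is $(j+1)$-light.
  \item[(ii)] If $h$ is $j$-light and $h_0=0$, then $\pi(h)$ is $j$-fair
    for every univariate polynomial $\pi$.
  \end{enumerate}
\end{lemma}

\begin{proof}
  (i) For $k\leq K^{j+1}$, the part of degree $k$ is itself a piece of
  level $j+1$. For larger $k$, its weight is at most
  $\beta^{K/4-k/(2K^j)}\leq\beta^{-k/(4K^j)}\leq\beta^{-k/K^{j+1}}$.

  (ii) Let $t=K^j$ and $t\leq k\leq d$. Then $\pi(h)_k$ is a linear
  combination of the $(h^e)_k$ for $1\leq e\leq d$. Each $(h^e)_k$ is the
  sum of the products $\prod_{i=1}^eh_{c_i-c_{i-1}}$ over the sequences
  $0=c_0<\cdots<c_e=k$. Mark the index $i$ if $(c_{i-1},c_i]$ contains a
  multiple of $t$. Group the sequences according to the triples
  $(i,c_{i-1},c_i)$ of their marked indices. There are at most $d^{3k/t}$
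  groups.

  The sum over one group is a product. Its factors are the marked
  $h_{c_i-c_{i-1}}$, together with one polynomial $(h^{e'})_{k'}$ for each
  maximal run of unmarked indices. Here $k'<t$, so the latter are pieces
  of level $j$. The product thus has weight at most $\beta^{-k/t}$.
  Finally, $\|\pi(h)_k\|\leq(d^4/\beta)^{k/t}\leq\beta^{-k/(2t)}$. \qed
\end{proof}

\begin{proof}[of Theorem~\ref{Thm_main}]
  Let $s'=(d+1)s$. It is enough to prove $s'\geq n^{-4}\beta^{K/4}$, so we
  may assume $s'\leq\beta^{K/4}$. We will show that $f$ is a linear
  combination of at most $s'$ polynomials which are $(D-1)$-fair. As
  $d\geq K^D$, this gives $\|f\|\leq s'\beta^{-K/2}$, and
  Lemma~\ref{Lem_main} concludes.

  Affine polynomials and monomials are $0$-light. A product of
  homogeneous $j$-light polynomials is $j$-light, hence $j$-fair. So, in a
  homogeneous circuit, Lemma~\ref{Lem_layers}(i) shows by induction that
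  the gates of the $(j+1)$th layer of products are $j$-fair. This settles
  the homogeneous case.

  In a general circuit, consider a product $\prod_i(g^{(i)})^{e_i}$ of at
  most $s$ distinct $j$-light gates, where $j+1<D$. If more than $d$ of
  its factors, counted with multiplicity, have constant term zero, then
  it vanishes up to degree $d$. Otherwise, add a parameter $z$ to each of
  these factors and interpolate from $z=1,\ldots,d+1$. This writes the
  product as a linear combination of $d+1$ products
  \[
    \prod_i(1+h^{(i)})^{e_i}=\exp\Big(\sum_ie_i\ln(1+h^{(i)})\Big),
  \]
  where the $h^{(i)}$ are $j$-light and have no constant term. The two
  series are truncated at degree $d$, which is possible since $d!\neq0$
  in $\F$. By Lemma~\ref{Lem_layers}, each logarithm is $j$-fair, the
  inner sum is $(j+1)$-light, and its exponential is $(j+1)$-fair. So each
  sum gate of the next layer is a combination of at most $s'$ polynomials
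  which are $(j+1)$-fair. It is $(j+2)$-light if $j+2<D$.

  If layer $1$ consists of sums, they are $0$-light. If it consists of
  products, the sums of layer $2$ are combinations of at most $s$
  monomials, which are $0$-fair. By induction, for $i\geq2$, a sum gate of
  layer $i$ is a combination of at most $s'$ polynomials which are
  $(i-2)$-fair, and it is $(i-1)$-light if $i\leq D$. The output lies in
  layer $D+1$. \qed
\end{proof}

\begin{proof}[of Lemma~\ref{Lem_main}]
  Fix an expression of $f$ as a sum of terms of values $v_i$, and let
  $W=\sum_i\beta^{-v_i}$. We must show that $\log W\geq-4\lambda$. Terms
  are homogeneous, so we may assume that they all have degree $d$.

  We may also assume that $\F$ is algebraically closed of characteristic
  $p>n$. Indeed, in characteristic zero, consider the ring generated by
  $1/n!$ and the coefficients of the pieces. Its quotient by a maximal
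  ideal is a finite field of characteristic larger than $n$. The
  expression remains valid over this field, once vanishing terms are
  dropped.

  \medskip\noindent\emph{Step 1: charges.} Index the coordinates of
  $\mathbb{R}^D$ by the levels. For $0\leq j\leq d$, let
  $\rho_j\in[0,1)^D$ have as $\ell$th coordinate the fractional part of
  $j/(2K^\ell)$. The \emph{charge} of a multidegree $a\in\mathbb{N}^d$ is
  \begin{equation}\label{Eq_charge}
    \chi(a)=\sum_{j=1}^da_j(\rho_j-\rho_{j-1})
    =\sum_{j=1}^{d-1}(a_j-a_{j+1})\rho_j+a_d\rho_d .
  \end{equation}
  In a piece of level $\ell$ and value $v\leq1$, every monomial has
  $\chi_\ell\equiv v/2$ modulo $1$. Hence it satisfies
  \begin{equation}\label{Eq_piece}
    |\chi_\ell|\geq v/2 .
  \end{equation}

  \medskip\noindent\emph{Step 2: a linear map from polynomials to
  tensors.} Let $\kappa=\lambda/(2\sqrt D)$. For $1\leq j<d$ we have
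  $\kappa|\rho_j|\leq w$, so we can complete $\kappa\rho_j$, by a last
  coordinate, to a vector $y_j\in E$ of norm $w$. Let $\xi_j$ and $\eta_j$
  be columns of $n$ new variables. Put
  $T_j=\Psi_{y_j}\otimes\Psi_{-y_j}$, using the variables $\xi_j$ in the
  first factor and $\eta_j$ in the second. We merge the two distinguished
  arguments into one, a polynomial of bidegree $(B,B)$ in
  $(\xi_j,\eta_j)$.

  Apply Proposition~\ref{Prop_cubes} to $T_j$, with $\nu=n^2$ and
  $\varphi(z)=(\xi_j^{\top}z\,\eta_j)^B$, where $z$ is an $n\times n$
  matrix. As $B<p$, the coefficients of $\varphi$ include a nonzero
  multiple of each monomial of bidegree $(B,B)$. We take $q$ large enough
  for all $j$. By the multinomial formula, $\varphi\circ\sigma$ is a
  linear combination of at most $(B+1)^{2^D}\leq n^d$ functions
  \[
    \prod_r(\xi_j^{\top}\zeta_{j,r}\,\eta_j)^{m_r},\qquad\sum_rm_r=B .
  \]
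  By (P4), one of them, $\Phi_j$, satisfies
  \begin{equation}\label{Eq_one}
    H(T_j\langle\Phi_j\rangle)\geq H(T_j)+C_q-2d\delta_0\lambda .
  \end{equation}
  Since $B=2^Dm$, some index $r_j$ has exponent at least $m$ in $\Phi_j$.
  Write $\zeta_j=\zeta_{j,r_j}$ and
  $\Phi_j=(\xi_j^{\top}\zeta_j\eta_j)^m\,\Theta_j$. Translate $T_j$ and
  its cubes by the vector $r_j$. The label $\zeta_j$ is now shared on
  $\{0,1\}^D$, for every $j$. The site $r_j$ holds the distinguished
  argument of $T_j$ and all the labels $\zeta_{j,r}$.

  For a polynomial $g$, let $\tilde g$ be the result of the substitution
  \[
    X_1=\xi_1^{\top}\zeta_1,\qquad
    X_j=\eta_{j-1}\xi_j^{\top}\zeta_j\quad(1<j<d),\qquad X_d=\eta_{d-1}.
  \]
  If $g$ has multidegree $a$, then $\tilde g$ has degree $a_j$ in $\xi_j$
  and $a_{j+1}$ in $\eta_j$. For $g$ of multidegree
  $\mathbf{m}=(m,\ldots,m)$, we define
  \[
    L(g)=\sum_{(\zeta_{j,r})}\Big(\bigotimes_jT_j\Big)
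    \Big(\tilde g\prod_j\Theta_j\Big)\otimes
    \bigotimes_je_{(\zeta_{j,r})_r},
  \]
  with the translated sites. The map $L$ is linear, and its sites form a
  set of width at most $\delta_0$. As
  $\tilde f=\prod_j\xi_j^{\top}\zeta_j\eta_j$, the tensor $L(f^m)$ is the
  product of the translates of the $T_j\langle\Phi_j\rangle$. Let
  $H_0=\sum_j(H(T_j)+C_q)$. By~(\ref{Eq_one}) and~(\ref{Eq_delta}),
  \begin{equation}\label{Eq_lower}
    H(L(f^m))\geq H_0-m\lambda/2 .
  \end{equation}

  \medskip\noindent\emph{Step 3: charged products are cheap.} Suppose
  that $g=\sum_{i=1}^MG_iG'_i$, where every $G_i$ has multidegree $a$ and
  every $G'_i$ has multidegree $\mathbf{m}-a$. We claim that
  \begin{equation}\label{Eq_upper}
    H(L(g))\leq H_0+\log M-\kappa\max_\ell|\chi_\ell(a)|+\tfrac52m\lambda .
  \end{equation}
  Choose adjacent vertices $u,u'$ of $\{0,1\}^D$ such that
  $\langle\chi(a),u-u'\rangle=-\max_\ell|\chi_\ell(a)|$. In $\Psi_{y_j}$,
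  split the distinguished argument into three factors of degrees $a_j$,
  $m-a_j$ and $B-m$, placed at $u$, $u'$ and $r_j$. Do the same in
  $\Psi_{-y_j}$, with $a_{j+1}$ in place of $a_j$. We have
  $|u-r_j|,|u'-r_j|\leq\sqrt D$, so Proposition~\ref{Prop_res} applies.
  The terms in $r_j$ cancel, and the two new tensors have total price at
  most
  \[
    H(T_j)+(a_j-a_{j+1})\langle y_j,u-u'\rangle+2m\lambda/d .
  \]
  Take the product of all these tensors, of all the shared labels
  $\zeta_{j,r}$, and of a wire of size $M$ between $u$ and $u'$. Then
  $L(g)$ is a restriction of this product. The site $u$ reads $i$ on the
  wire, reads the labels $\zeta_1,\ldots,\zeta_{d-1}$, and evaluates its
  new arguments at $\tilde G_i$. The site $u'$ does the same with
  $\tilde G'_i$. The site $r_j$ evaluates the two third factors at
  $\Theta_j$. The labels are kept and the wire is summed out. This works
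  also when some of these sites coincide. Therefore
  \[
    H(L(g))\leq H_0+\log M+2m\lambda+
    \kappa\Big\langle\sum_{j<d}(a_j-a_{j+1})\rho_j,\;u-u'\Big\rangle .
  \]
  By~(\ref{Eq_charge}), the last term is at most
  $-\kappa\max_\ell|\chi_\ell(a)|+\kappa m$. As $\kappa\leq\lambda/2$,
  this proves~(\ref{Eq_upper}).

  \medskip\noindent\emph{Step 4: $f^m$ is a sum of charged products.}
  Raise the expression of $f$ to the power $m$. We obtain terms of value
  at most $dm$, and the sum of $\beta^{-v}$ over their values $v$ is
  $W^m$. So, for each integer $V$ with $0\leq V\leq dm$, at most
  $W^m\beta^{V+1}$ of them have their value in $[V,V+1)$.

  Consider one such term. For some level $\ell$, its pieces of level
  $\ell$ have total value at least $V/D$. As long as two of these pieces
  have value at most $1/2$, multiply them together. At most $2V+2$ pieces
  of level $\ell$ remain. Split each of them in two, according to whether
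  its monomials have $\chi_\ell\geq0$ or $\chi_\ell<0$, and expand. The
  term becomes a sum of at most $4^{V+1}$ products. In each product, the
  split pieces of one of the two signs have total value at least $V/(2D)$.
  Let $G$ be their product, and $G'$ the product of all the other factors.
  By~(\ref{Eq_piece}), every monomial of $G$ has
  $|\chi_\ell|\geq V/(4D)$.

  Now keep only the part of multidegree $\mathbf{m}$ of each $GG'$, and
  sort the result by the multidegree $a$ taken from $G$. We get
  $f^m=\sum_{V,a}g_{V,a}$, with at most $(dm+1)(m+1)^d\leq n^{2d}$
  summands. Each nonzero $g_{V,a}$ has the form considered in Step~3, with
  \[
    M\leq W^m(4\beta)^{V+1}\qquad\text{and}\qquad
    \max_\ell|\chi_\ell(a)|\geq\frac V{4D}.
  \]
  By the choice of $\beta$, we have
  $\log(4\beta)\leq2\log\beta=\kappa/(4D)$. So~(\ref{Eq_upper}) gives
  \[
    H(L(g_{V,a}))\leq H_0+m\log W+3m\lambda .
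  \]
  By (P4) and~(\ref{Eq_delta}), summing over $(V,a)$ adds at most
  $2d\delta_0\lambda\leq m\lambda/2$. Comparing with~(\ref{Eq_lower}), we
  obtain $m\log W\geq-4m\lambda$. \qed
\end{proof}

\section{An upper bound}\label{Sec_upper}

The matching circuits are known, and we recall their construction to
complete the proof of Theorem~\ref{Thm_tight}. By~\cite{GKKS13} (see
also~\cite[Corollary~1]{Tav13}), a rational polynomial in $N$ variables,
of degree $k=N^{O(1)}$, with a branching program of size $s$, has a
$\sum\prod\sum$ circuit of size $2^{O(\sqrt{k\log N\log s})}$. For
$k\leq n$, all the entries of a product of $k$ matrices of order $n$ can
therefore be computed in depth three and size $n^{O(\sqrt k)}$.

\begin{proposition}
  Fix $\Gamma\geq2$ and $\Delta\geq1$, and let $d\leq n$. Then
  $\IMM_{n,d}$ has a homogeneous circuit of depth $2\Delta$ and size
  $n^{O(d^{1/\Delta})}$. In characteristic zero, it has a circuit of depth
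  $\Gamma$ and size $n^{O(d^{1/(\Gamma-1)})}$.
\end{proposition}

\begin{proof}
  We multiply the matrices in rounds, each round replacing blocks of
  consecutive matrices by their products. In size $n^{O(k)}$, a
  $\sum\prod$ round handles blocks of length $k$ by direct expansion, and
  a $\sum\prod\sum$ round handles blocks of length $k^2$.

  For the first claim, use $\Delta$ rounds of the first kind with
  $k=\lceil d^{1/\Delta}\rceil$. For the second, let
  $k=\lceil d^{1/(\Gamma-1)}\rceil$. If $\Gamma$ is odd, use
  $(\Gamma-1)/2$ rounds of the second kind. If $\Gamma$ is even, use one
  round of the first kind and then $(\Gamma-2)/2$ rounds of the second
  kind. After merging adjacent layers of sums, the depth is $\Gamma$. In
  both cases we can multiply $k^{\Gamma-1}\geq d$ matrices. \qed
\end{proof}

Our lower bounds do not cover all degrees up to $n$, and they give
nothing new for circuits of unrestricted depth. The main restriction
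comes from Proposition~\ref{Prop_res}, where $n$ has to exceed the number
$d^{O(D)}$ of lattice points in a ball.

\begin{question}
  Does $\IMM_{n,n}$ require size $n^{\Omega(n^{1/(\Gamma-1)})}$ at every
  constant depth $\Gamma$?
\end{question}

\end{document}
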